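\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bG}{\mathbf G}
\newcommand{\bS}{\mathbf S}
\newcommand{\bU}{\mathbf U}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fa}{\mathfrak a}
\newcommand{\hG}{\widehat\Gamma}
\newcommand{\SL}{\mathbf{SL}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\head}[1]{\bigskip\noindent\textbf{#1}}
\newcommand{\pf}{\medskip\noindent\textbf{Proof:} }
\newcommand{\ep}{\hfill$\blacksquare$\medskip}

\begin{document}

\title{Quasi-isometric rigidity of perfect arithmetic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify up to quasi-isometry the integer points of perfect algebraic groups whose Levi quotient is $\Q$-simple, $\Q$-isotropic and free of real rank one factors. The unipotent radical may be of any nilpotency class. When the center is finite, we compute the quasi-isometry group and prove quasi-isometric rigidity.
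\end{abstract}

\section{Introduction}

The quasi-isometric classification of irreducible lattices in semisimple Lie groups was completed in the 1990s; see \cite{Fa}. For non-cocompact lattices with no rank one factors, Eskin proved that every quasi-isometry is close to a commensurator \cite{Es}. Dru\c tu gave a second proof \cite{Dr}, and Wortman extended the result to $S$-arithmetic lattices \cite{Wo}.

At the other extreme are lattices in solvable Lie groups. After the work of Eskin-Fisher-Whyte \cite{EFW}, a recent preprint proves that the class of virtually polycyclic groups is closed under quasi-isometry \cite{OA}.

A general Lie group has both a radical and a semisimple part, and much less is known about its lattices. Kleiner-Leeb treated products of a nilpotent group with a symmetric space \cite{KL}, where the two parts do not interact. Whyte developed a theory of coarse bundles, whose sharpest results concern groups acting on trees with abelian stabilizers \cite{Wh}.

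Here we solve the classification and rigidity problems for a large class of lattices in which the two parts do interact. The simplest members are $\Z^n\rtimes\SL_n(\Z)$ for $n\ge3$ and $\Z^{2g}\rtimes\mathbf{Sp}_{2g}(\Z)$ for $g\ge 2$. The class also contains the automorphism group of the free nilpotent group of rank $n\geq 3$ and class at most $n$. Section 5 has further examples.

\head{Summary of definitions to come.} Let $\bG=\bU\rtimes\bS$ be a $\Q$-group with $\bU$ unipotent and $\bS$ semisimple and simply connected. Write $G$, $U$ and $S$ for the groups of real points. We call $\bG$ \emph{admissible} if it is perfect, $\bS$ is almost $\Q$-simple and $\Q$-isotropic, and each simple factor of $S$ has real rank at least $2$.

We let $\Gamma=\bG(\Z)$, and we let $Z$ be the intersection of $U$ with the center of $G$. Thus $Z$ is trivial exactly when $G$ has finite center. Primes denote the same objects for a second group $\bG'$.

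An isomorphism of Lie groups $\Psi:G\to G'$ is \emph{commensurating} if the induced isomorphism $S\to S'$ takes $\bS(\Z)$ to a group commensurable with $\bS'(\Z)$. No rationality is required along $U$.

\head{Quasi-isometries of perfect arithmetic groups.}

\head{Theorem 1.1} \emph{Let $\bG$ and $\bG'$ be admissible.}
\begin{quote}
\emph{(i) For every quasi-isometry $\phi:\Gamma\to\Gamma'$ there is a unique commensurating isomorphism $\Psi:G\to G'$ such that $\{\Psi(g)^{-1}\phi(g)\mid g\in\Gamma\}$ has relatively compact image in $G'/Z'$.}

\medskip\noindent
\emph{(ii) The groups $\Gamma$ and $\Gamma'$ are quasi-isometric if and only if there is a commensurating isomorphism $G\to G'$.}

\medskip\noindent
\emph{(iii) If $G$ has finite center, then $\phi\mapsto\Psi$ identifies the quasi-isometry group $\mathcal{QI}(\Gamma)$ with the group of commensurating automorphisms of $G$.}
\end{quote}

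For instance, if $n\ge 3$ then
$$\mathcal{QI}\big(\Z^n\rtimes\SL_n(\Z)\big)\cong\R^n\rtimes\big(\R^\times\cdot\mathbf{GL}_n(\Q)\big).$$

\head{Quasi-isometric rigidity.}

\head{Corollary 1.2} \emph{Let $\bG$ be admissible with finite center, and let $\Lambda$ be a finitely generated group quasi-isometric to $\Gamma$.}
\begin{quote}
\emph{(i) A finite index subgroup of $\Lambda$ maps with finite kernel onto a lattice of $G$ whose projection to $S$ is commensurable with $\bS(\Z)$.}

\medskip\noindent
\emph{(ii) If $\bU$ is abelian, then that lattice is abstractly commensurable with $\Gamma$.}
\end{quote}

\head{Bibliographic note.} For trivial $\bU$ these results are Eskin's, and we use his theorem for the quotient $\bS(\Z)$.

The proof that quasi-isometries preserve the cosets of the radical (Proposition 8.1) is Whyte's argument with top-dimensional cycles; see \cite{Wh} and Mosher's account \cite{Mo}. The group $\Z^n\rtimes\SL_n(\Z)$ is a natural application of that method, and we claim no priority for this one example.

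Our contribution is the analysis of quasi-isometries along the radical, for every representation and every nilpotency class. It borrows two ideas besides the one described next. Showing that a map is affine because it preserves many foliations goes back to Schwartz's action rigidity \cite{Sch}. Showing that a boundary map is algebraic by studying it along centralizers of singular elements goes back to Margulis \cite{Mar}.

\head{Similarities and differences between our proof and Wortman's.} In \cite{Wo}, following \cite{Es}, a quasi-isometry is restricted to almost every flat, since almost every flat stays mostly near the lattice. This gives a boundary function defined almost everywhere. The function is shown to behave well on the set of chambers containing a given face, and it is then completed by algebra rather than by topology.

We apply this scheme to a section of the flat bundle defined by a representation of $S$. The boundary function now takes values in a vector bundle over the Furstenberg boundary. It is algebraic on the chambers containing a face, and we complete it by highest weight theory in place of the Borel-Tits theorem. The conclusion is that a section with controlled increments is close to a constant one. An induction along the radical then turns quasi-isometries into homomorphisms.

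\section{Definitions}

\head{Arithmetic groups.} We fix an admissible $\bG$. The group $S$ is connected, and its finite-dimensional representations, which we call \emph{$S$-modules}, are algebraic. Choose a torsion-free finite index subgroup $\Gamma_0<\bS(\Z)$ that preserves a lattice $\Pi<U$ commensurable with $\bU(\Z)$. We replace $\Gamma$ by the commensurable group $\Pi\rtimes\Gamma_0$.

\head{$S$-groups.} An \emph{$S$-group} is a simply connected nilpotent Lie group $U$ with an action $(s,u)\mapsto s\cdot u$ of $S$ by automorphisms. It is \emph{$S$-perfect} if $U/[U,U]$ has no nonzero $S$-fixed vector. The radical of an admissible group is $S$-perfect.

Fix a norm on the Lie algebra $\fu$. Put $\|u\|=\|\log u\|$, and let $B=\{u\mid\|u\|\le1\}$. Quotients carry the quotient norm.

\head{Word metrics.} Let $\Sigma$ be a finite symmetric generating set of $\Gamma_0$. We give
$$\hG=U\rtimes\Gamma_0$$
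the word length $|\cdot|$ of the compact generating set $B\cup\Sigma$, and we write $\pi:\hG\to\Gamma_0$ for the projection. As $\Gamma$ is cocompact in $\hG$, the two groups are quasi-isometric. A commensurating isomorphism restricts to an isomorphism between finite index subgroups of $\hG$ and $\hG'$, so it induces a quasi-isometry $\Gamma\to\Gamma'$.

Let $d$ be a left-invariant Riemannian metric on $S$. By Lubotzky-Mozes-Raghunathan \cite{LMR}, the word metric on $\Gamma_0$ is bilipschitz to the restriction of $d$.

\head{Lemma 2.1} \emph{If $y\in\Gamma_0$ is unipotent, or if $y\in U$ and $U$ is $S$-perfect, then $|y^j|=O(\log j)$.}

\pf The first case follows from \cite{LMR}. For the second, recall that $\Gamma_0$ contains an $\R$-regular element \cite{PR}. It contracts a nonzero subspace of each nontrivial irreducible $S$-module, and the $\Gamma_0$-translates of that subspace span the module. Hence the Lie algebra $\fu$ is generated by vectors $X_1,\dots,X_l$, each contracted exponentially by some element of $\Gamma_0$. Conjugating by powers of that element gives $|\exp tX_i|=O(\log(2+|t|))$. In a nilpotent group, $y^j$ is a product of a bounded number of elements $\exp tX_i$ with $|t|$ at most polynomial in $j$. \ep

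We always use Lemma 2.1 together with the fact that a polynomial in $j$ bounded by a power of $\log j$ is constant.

\head{Rational horospherical subgroups.} By this we mean the real points $R$ of the unipotent radical of a minimal $\Q$-parabolic subgroup of $\bS$. The group $\Gamma_0\cap R$ is Zariski dense in $R$. Since $\bS$ is almost $\Q$-simple, two opposite such subgroups generate a Zariski dense subgroup. In particular, so do the unipotent elements of $\Gamma_0$.

\head{Lemma 2.2} \emph{Let $E$ be an $S$-module and $R$ a rational horospherical subgroup. If $R'$ is opposite to $R$, then $E^R\cap E^{R'}=E^S$. The spaces $E^{R'}$, for $R'$ opposite to $R$, span $E$.}

\pf The first claim is immediate. For the second, fix $R'$ with normalizer $Q'$. The span of the spaces $yE^{R'}$ for $y\in\Gamma_0\cap R$ is $R$-invariant. As $RQ'$ is Zariski dense in $S$, this span contains the submodule generated by $E^{R'}$. A complement to that submodule has no nonzero $R'$-fixed vector, so it is zero. \ep

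\section{Notes}

\head{Remarks on Theorem 1.1.} The quotient by $Z'$ in part (i) is necessary. If $z:\Gamma_0\to Z$ is an unbounded Lipschitz function, then $g\mapsto g\,z(\pi(g))$ is a quasi-isometry of $\hG$ that is not close to any automorphism.

Perfectness is needed for a similar reason. Without it, the class would include the product of $\bS(\Z)$ with any finitely generated torsion-free nilpotent group.

\head{Remarks on Corollary 1.2.} Part (ii) fails for nonabelian $\bU$; see Example (C). So the real group $G$ is determined by the geometry of $\Gamma$, while its rational structure is determined only on the quotient $S$.

\head{What is not proved.} We do not settle the problem for all lattices in Lie groups. In particular, we say nothing about cocompact lattices, for which Proposition 8.1 has no evident analogue. Nor do we treat rank one factors, reducible quotients $\Gamma_0$, or radicals that are not nilpotent.

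\section{Outline}

\head{Preserving the radical.} In Section 8 we show that a quasi-isometry permutes the cosets of $U$ up to bounded error. It then induces a quasi-isometry of $\Gamma_0$, to which Eskin's theorem applies. This reduces the problem to maps $U\rtimes\Gamma_0\to U'\rtimes\Gamma_0$ that cover the identity.

\head{Maps of bundles.} In Section 7 we compare such a map with a homomorphism, one central layer $V$ of $U'$ at a time. We allow errors that are polynomial in the word length. These absorb the layers on which $S$ acts trivially. Moving the basepoint removes the errors at the end.

\head{The boundary function.} On a nontrivial layer, the discrepancy along each coset $u\Gamma_0$ is a function $\Gamma_0\to V$ with controlled increments. Section 9 uses generic flats to attach a boundary function to it. Section 6 completes that function to a single vector of $V$. Logically Section 9 comes first, but we postpone its estimates and quote only their outcome.

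\section{Examples}

\head{Example (A)} For $G=\R^n\rtimes\SL_n(\R)$ with $n\ge3$, every automorphism is conjugation by an affine map. It is commensurating when its linear part is a real multiple of a rational matrix. This gives the formula after Theorem 1.1.

\head{Example (B)} Let $V$ and $V'$ be rational representations of $\SL_n$, $n\ge3$, with no nonzero fixed vectors. Then $V(\Z)\rtimes\SL_n(\Z)$ and $V'(\Z)\rtimes\SL_n(\Z)$ are quasi-isometric if and only if $V'$ is isomorphic to $V$ or to $V^*$. For $W=\Q^3$, the modules $W\oplus W$, $W\oplus W^*$ and $\mathrm{Sym}^2W$ give three quasi-isometry classes of extensions of $\SL_3(\Z)$ by $\Z^6$.

\head{Example (C)} Let $q$ be a nondegenerate symmetric bilinear form on $\Q^2$, and let $W=\Q^3$. Define a Lie algebra with an action of $\SL_3$ by
$$\fu_q=(W\otimes\Q^2)\oplus\textstyle\bigwedge^2W,\qquad[w\otimes x,w'\otimes x']=q(x,x')\,w\wedge w'.$$
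The forms $x^2+y^2$ and $x^2+2y^2$ are equivalent over $\R$, so they give quasi-isometric arithmetic groups. By superrigidity, a commensurability between these groups would give an $\SL_3$-equivariant isomorphism of the two Lie algebras over $\Q$. The forms would then be similar over $\Q$, which their discriminants forbid.

\head{Example (D)} Let $\mathfrak f=\bigoplus_{j\le c}\mathfrak f_j$ be the free nilpotent Lie algebra of class $c$ on $W=\Q^n$, with $n\ge3$ and $c\le n$. The automorphism group of the corresponding free nilpotent group is commensurable with $(\bU\rtimes\SL_n)(\Z)$, where $\fu\cong\bigoplus_{j=2}^c\Hom(W,\mathfrak f_j)$ as a module. A primitive $n$-th root of unity in the center of $\SL_n$ acts nontrivially on each summand. So $\fu^S=0$, and Corollary 1.2(i) applies.

\head{Example (E)} The Jacobi group is the semidirect product of the integral Heisenberg group of dimension $2g+1$ with $\mathbf{Sp}_{2g}(\Z)$. For $g\ge2$ it is admissible with $Z=\R$, so it is covered by Theorem 1.1(i) and (ii).

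\section{Completing the boundary function}

\head{Proposition 6.1} \emph{Let $V$ be an $S$-module with $V^S=0$, and let $m\ge0$. There is a constant $C$ with the following property. If $s:\Gamma_0\to V$ satisfies}
\begin{equation}\tag{6.1}
\big\|\gamma^{-1}\big(s(\gamma\sigma)-s(\gamma)\big)\big\|\le(1+|\gamma|)^m\qquad(\gamma\in\Gamma_0,\ \sigma\in\Sigma),
\end{equation}
\emph{then there is $v\in V$ such that $\|\gamma^{-1}(s(\gamma)-v)\|\le C(1+|\gamma|)^m$ for all $\gamma\in\Gamma_0$.}

\bigskip

By complexifying and decomposing, we may assume that $V$ is a nontrivial irreducible complex module.

\head{Weights.} Let $S=KAN$ be an Iwasawa decomposition. Let $\fa$ be the Lie algebra of $A$, let $M$ be the centralizer of $A$ in $K$, and let $P=MAN$. Give $V$ a $K$-invariant Hermitian norm.

Write $V=\bigoplus V_\mu$ for the decomposition into weight spaces of $\fa$. Let $\chi$ be the lowest weight and $p:V\to V_\chi$ the projection. The kernel of $p$ is $P$-invariant, so $P$ acts on $V_\chi=V/\ker p$. In this action $N$ is trivial and the Lie algebra of $MA$ is irreducible.

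For each simple restricted root $\alpha$, choose $a_\alpha\in\fa$ on which $\alpha$ vanishes and the other simple roots are positive. Let $M_\alpha$ be the centralizer of $a_\alpha$ in $S$.

\head{A boundary function defined a.e.} The following is proved in Section 9.

\head{Lemma 9.3} \emph{There are a co-null left $\Gamma_0$-invariant set $\mathcal U\subseteq S$, a bounded set $\mathcal O\subseteq\mathcal U$ of positive measure, and a constant $C$, such that the following holds. For every $s$ satisfying \textup{(6.1)} there are measurable functions $F:\mathcal U\to V_\chi$ and $F_\alpha:\mathcal U\to V$ with:}
\begin{quote}
\emph{(i) $F(gh)=h^{-1}F(g)$ if $h\in P$ and $g,gh\in\mathcal U$;}

\noindent\emph{(ii) $F(gh)=p\big(h^{-1}F_\alpha(g)\big)$ if $h\in M_\alpha$ and $g,gh\in\mathcal U$;}

\noindent\emph{(iii) $\|F(\gamma b)-p(b^{-1}\gamma^{-1}s(\gamma))\|\le C(1+|\gamma|)^m$ if $\gamma\in\Gamma_0$ and $b\in\mathcal O$.}
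\end{quote}

Part (i) says that $F$ is a section of a vector bundle over $S/P$. Part (ii) says that it is algebraic on the set of chambers containing a given face of codimension one.

\head{Lemma 6.2} \emph{The function $F$ is essentially bounded on compact sets.}

\pf Let $K_\alpha=K\cap M_\alpha$, with its Haar probability measure. The functions $f(k)=p(k^{-1}w)$ on $K_\alpha$, for $w\in V$, form a finite-dimensional space. For each of them, $\|f\|^2$ is a real analytic function on the connected manifold $K_\alpha/M$. So a nonzero $f$ vanishes only on a null set. By compactness of the unit sphere in this space, there is $\eta>0$ such that every such $f$ satisfies $\|f(k)\|\ge\eta\|f(1)\|$ with probability at least $1/2$.

Let $\alpha_1,\dots,\alpha_l$ be the simple roots in a reduced word for the longest element of the Weyl group. Choose $k_i\in K_{\alpha_i}$ independently, and let $\nu$ be the law of $k_1\cdots k_l$. Apply Lemma 9.3(ii) $l$ times and use Fubini's theorem. For a.e.\ $g\in S$ we obtain
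\begin{equation}\tag{6.2}
\nu\big\{k\in K\ \big|\ \|F(gk)\|\ge\eta^l\|F(g)\|\big\}\ge2^{-l}.
\end{equation}

The Bott-Samelson map $K_{\alpha_1}\times_M\cdots\times_MK_{\alpha_l}/M\to K/M$ is an analytic surjection from a connected manifold. Also $\nu$ is right $M$-invariant. Hence $\nu$ is absolutely continuous on $K$. Choose $\varepsilon>0$ so that sets of Haar measure less than $\varepsilon$ have $\nu$-measure less than $2^{-l}$.

Choose $g_0$ so that, for a.e.\ $k'\in K$, the point $g=g_0k'$ lies in $\mathcal U$ and satisfies (6.2). Choose $t$ so that $\{k\mid\|F(g_0k)\|\ge t\}$ has Haar measure less than $\varepsilon$. Every left translate of this set has $\nu$-measure less than $2^{-l}$. So (6.2) gives $\|F(g_0k')\|\le\eta^{-l}t$ for a.e.\ $k'$. Since $S=g_0KAN$, the lemma follows from Lemma 9.3(i). \ep

\head{Lemma 6.3} \emph{There is $v\in V$ such that $F(g)=p(g^{-1}v)$ for a.e.\ $g\in S$.}

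\pf Assume $F\ne0$. By Lemma 6.2 we can regard $F$ as a distribution on $S$. Let the Lie algebra $\mathfrak s$ of $S$ act on distributions by differentiating right translation.

Identify $V_\chi^*$ with the $N$-fixed subspace of $V^*$, which has weight $-\chi$. By Lemma 9.3(i), the map $\ell\mapsto\ell\circ F$ is a $P$-equivariant isomorphism from $V_\chi^*$ onto a space $E_0$ of distributions. Let $E$ be the $\mathfrak s$-module generated by $E_0$. It is a quotient of the generalized Verma module induced from $V_\chi^*$. So $\fa$ acts diagonalizably on $E$ with finite multiplicities, and each weight is $-\chi$ minus a sum of positive roots.

By Lemma 9.3(ii), the $M_\alpha$-translates of $E_0$ span a finite-dimensional space. The vectors of $E$ that are finite under the Lie algebra of $M_\alpha$ form an $\mathfrak s$-submodule, and therefore make up all of $E$. It follows that the set of weights of $E$ is invariant under the reflection in $\alpha$.

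This holds for each simple root, so the set of weights is invariant under the Weyl group. It has only finitely many dominant members, so it is finite. Thus $E$ is finite-dimensional. Being a semisimple quotient of the generalized Verma module, $E$ is its unique irreducible quotient $V^*$.

So $\ell\mapsto\ell\circ F$ extends to an $\mathfrak s$-equivariant map defined on $V^*$. Equivalently, there is a $V$-valued distribution $\widetilde F$ with $p\widetilde F=F$ whose derivative along each $X\in\mathfrak s$ is $-X\widetilde F$. Then $g\widetilde F(g)$ has zero derivative, so it is a constant $v$. \ep

\head{Proof of Proposition 6.1:} By Lemmas 6.3 and 9.3(iii), for every $\gamma\in\Gamma_0$ and a.e.\ $b\in\mathcal O$,
$$\big\|p\big(b^{-1}\gamma^{-1}(s(\gamma)-v)\big)\big\|\le C(1+|\gamma|)^m.$$
The set $\mathcal O$ has positive measure and $V$ is irreducible, so $w\mapsto\int_{\mathcal O}\|p(b^{-1}w)\|\,db$ is a norm on $V$. It does not depend on $s$. Integrating the inequality over $\mathcal O$ proves the proposition. \ep

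\section{Maps of bundles}

\head{Affine maps of the radical.}

\head{Lemma 7.1} \emph{Let $U$ be $S$-perfect, and let $V$ be an $S$-module with $V^S=0$. Suppose $f:U\to V$ satisfies}
\begin{equation}\tag{7.1}
\big\|\gamma^{-1}\big(f(u(\gamma\cdot b))-f(u)\big)\big\|\le D(1+|u|+|\gamma|)^m
\end{equation}
\emph{for all $u\in U$, $\gamma\in\Gamma_0$ and $b\in B$. Then $f=f(1)+L$ for a continuous $S$-equivariant homomorphism $L:U\to V$, and $\|L\|\le D$ on $B$.}

\pf We induct on $\dim U$, and we may assume $f(1)=0$.

Let $R$ be a rational horospherical subgroup. We first show that
\begin{equation}\tag{7.2}
f(uw)-f(u)\in V^R\qquad(u\in U,\ w\in U^R).
\end{equation}
The group $U^R$ is connected, so it suffices to treat $w\in U^R\cap B$. Take $y\in\Gamma_0\cap R$, and apply (7.1) with $\gamma=y^j$ and $b=w$. By Lemma 2.1, the polynomial $j\mapsto y^{-j}(f(uw)-f(u))$ is bounded by a power of $\log j$, so it is constant. Zariski density gives (7.2).

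Let $U_c$ be the center of $U$. Take $c\in U_c^R$, and put $h(u)=f(uc)-f(u)$. The values of $h$ lie in $V^R$. If $R'$ is opposite to $R$ and $w\in U^{R'}$, then
$$h(uw)-h(u)=\big(f(ucw)-f(uc)\big)-\big(f(uw)-f(u)\big)\in V^{R}\cap V^{R'}=0.$$
By Lemma 2.2 these groups $U^{R'}$ generate $U$, so $h$ is constant. By the same lemma, the groups $U_c^R$ generate $U_c$ as $R$ varies. Hence $f(uc)-f(u)$ is independent of $u$ for every $c\in U_c$.

For $w\in U$, the function $f_w(u)=f(wu)-f(u)$ therefore descends to $U/U_c$. There it satisfies (7.1) with a larger constant. By induction,
$$f(wu)=f(w)+f(u)+L_w(u)$$
for a homomorphism $L_w:U\to V$. The identity $f_{ww'}(u)=f_w(w'u)+f_{w'}(u)$ shows that $L_{ww'}=L_w+L_{w'}$. So for $b\in B$,
$$f(w^jb)-f(w^j)=f(b)+jL_w(b).$$
By (7.1) and Lemma 2.1, the left side is bounded by a power of $\log j$. Thus $L_w=0$, and $f$ is a homomorphism. It is bounded by $D$ on $B$, so it is continuous.

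Finally, view $f$ as an element of $\Hom(\fu,V)$. By (7.1) with $u=1$, the norm of $\gamma^{-1}\circ f\circ\gamma$ is at most polynomial in $|\gamma|$. By Lemma 2.1, $f$ is fixed by the unipotent elements of $\Gamma_0$, and hence by $S$. \ep

\head{Tempered maps.} Let $U$ and $U'$ be $S$-groups. A \emph{bundle map} is a function $\phi:U\rtimes\Gamma_0\to U'\rtimes\Gamma_0$ that commutes with the projections to $\Gamma_0$. It is \emph{tempered} if there are constants $D$ and $m$ with
$$\big\|\pi(x)^{-1}\phi(g)^{-1}\phi(gx)\big\|\le D(1+|g|)^m\qquad(g\in\hG,\ x\in B\cup\Sigma).$$
A coarsely Lipschitz bundle map is tempered with $m=0$.

For bundle maps $\phi$ and $\psi$, we write $\phi\approx\psi$ if $\|\psi(g)^{-1}\phi(g)\|$ is at most polynomial in $|g|$. Multiplication in $U'$ is polynomial, so $\approx$ is an equivalence relation that preserves temperedness.

An $S$-equivariant continuous homomorphism $\tau:U\to U'$ extends to $U\rtimes S$ by $\tau(us)=\tau(u)s$. A \emph{standard map} is a homomorphism
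$$\Psi(g)=u_0\,\tau(g)\,u_0^{-1}\qquad\text{with }u_0\in U'.$$
Note that $\Psi\approx u_0\tau$, and that a composition of standard maps is standard.

\head{Proposition 7.2} \emph{Let $U$ be $S$-perfect. Every tempered bundle map $\phi$ satisfies $\phi\approx\Psi$ for a unique standard map $\Psi$. If $\phi(1)=1$, then $u_0$, $\tau$ and the constants in $\phi\approx\Psi$ can be bounded in terms of $D$ and $m$.}

\pf Suppose $\Psi_1\approx\Psi_2$ are standard, and let $y$ be as in Lemma 2.1. Then $\Psi_1(y)^{-j}\Psi_2(y)^j$ is a polynomial in $j$ bounded by a power of $\log j$. So $\Psi_1(y)=\Psi_2(y)$. Such elements generate a Zariski dense subgroup, which proves uniqueness.

For existence, we may multiply $\phi$ on the left by $\phi(1)^{-1}$ and so assume $\phi(1)=1$. All bounds below depend only on $D$, $m$ and the groups.

Assume first that $U$ is the free nilpotent group on an $S$-module $W$ with $W^S=0$, and that its class is at least that of $U'$. We induct on $\dim U'$. Let $V$ be an irreducible submodule of the center of $U'$, written additively. By induction, the map $\phi$ modulo $V$ is equivalent to some $\bar u_0\bar\tau$.

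Fix an $S$-equivariant linear section of $\fu'\to\fu'/V$. Use it to lift $\bar u_0$ to $u_0$, to lift the error terms, and to lift $\bar\tau|_W$. Since $U$ is free, the last of these extends to an equivariant homomorphism $\tau:U\to U'$. We obtain
$$\phi\approx\phi_1,\qquad\phi_1(g)=\zeta(g)\,u_0\,\tau(g),$$
for a function $\zeta:\hG\to V$ with $\zeta(1)$ bounded. The map $\phi_1$ is tempered and $V$ is central in $U'$. Hence there are $D_1$ and $m_1$ with
\begin{equation}\tag{7.3}
\big\|\pi(g)^{-1}\big(\zeta(gx)-\zeta(g)\big)\big\|\le D_1(1+|g|)^{m_1}\qquad(x\in B\cup\Sigma).
\end{equation}

If $S$ acts trivially on $V$, then summing (7.3) along a word shows that $\zeta$ grows polynomially. So $\phi\approx u_0\tau$.

Otherwise, apply Proposition 6.1 to $\gamma\mapsto\zeta(u\gamma)$, rescaled, for each $u\in U$. This gives $f(u)\in V$ with
\begin{equation}\tag{7.4}
\big\|\gamma^{-1}\big(\zeta(u\gamma)-f(u)\big)\big\|\le CD_1(1+|u|)^{m_1}(1+|\gamma|)^{m_1}.
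\end{equation}
For $b\in B$ we have $u\gamma b=u(\gamma\cdot b)\gamma$. So (7.3) and (7.4) show that $f$ satisfies (7.1). By Lemma 7.1, $f=v+L$ with $v$ and $L$ bounded. The formula $\tau'(u)=L(u)\tau(u)$ defines an equivariant homomorphism. Since $|\gamma|\le|u\gamma|$ and $|u|\le2|u\gamma|$, inequality (7.4) says that $\phi_1\approx(vu_0)\tau'$. This completes the induction.

For general $U$, let $W$ be an $S$-invariant complement to $[\fu,\fu]$ in $\fu$. Let $\widetilde U$ be the free nilpotent group on $W$ of sufficiently large class, with its equivariant surjection $q:\widetilde U\to U$. We have shown that $\phi\circ q\approx\widetilde\Psi$ for a standard map $\widetilde\Psi$. If $w\in\ker q$, then $\phi(q(w^j))=1$. So $\|\widetilde\Psi(w)^j\|$ is bounded by a power of $\log j$, and $\widetilde\Psi(w)=1$. Thus $\widetilde\Psi=\Psi\circ q$ with $\Psi$ standard. Every element of $\hG$ has a lift of the same word length, so $\phi\approx\Psi$. \ep

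\head{Removing the error.} Let $Z'$ be the intersection of $U'$ with the center of $G'=U'\rtimes S$.

\head{Lemma 7.3} \emph{Let $U$ be $S$-perfect, and let $\phi$ be a coarsely Lipschitz bundle map with $\phi\approx\Psi$ for a surjective standard map $\Psi$. Then $e(h)=\Psi(h)^{-1}\phi(h)$ is bounded in $U'/Z'$.}

\pf For $h\in\hG$, put
$$\phi_h(g)=\phi(h)^{-1}\phi(hg)=e(h)^{-1}\Psi(g)\,e(hg).$$
These are bundle maps with $\phi_h(1)=1$, and they are tempered with constants independent of $h$. The standard map equivalent to $\phi_h$ is $e(h)^{-1}\Psi(\cdot)e(h)$. By Proposition 7.2, these standard maps form a bounded family.

Choose $x_1,\dots,x_l\in\hG$ generating a Zariski dense subgroup of $G$, and let $U'$ act by conjugation on the tuple $(\Psi(x_i))_i$. The stabilizer is $Z'$. Orbits of unipotent groups on affine varieties are closed, so the orbit map is proper on $U'/Z'$. The lemma follows. \ep

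\section{Quasi-isometries coarsely preserving the radical}

\head{Top-dimensional cycles.}

\head{Proposition 8.1} \emph{Let $\bG$ and $\bG'$ be admissible. A quasi-isometry $\phi:\Gamma\to\Gamma'$ takes each coset of $\Pi$ to within bounded Hausdorff distance of a coset of $\Pi'$. The bound depends only on the quasi-isometry constants. Consequently $\phi$ induces a quasi-isometry $\bar\phi:\Gamma_0\to\Gamma_0'$.}

\pf Let $X$ be the symmetric space of $S$, and put $r=\dim X-\mathrm{rank}_\Q\bS$. Then $r\ge3$. By Borel-Serre \cite{BS}, $\Gamma_0$ has a finite classifying space and cohomological dimension $r$. So it has a finite classifying complex $Y_0$ of dimension $r$ \cite[VIII.7]{Br}.

Triangulate the manifold $U/\Pi$, and let $n$ be its dimension. There is a finite classifying complex $Y$ for $\Gamma$ with a map to $Y_0$, such that the part of $Y$ over each open cell is the product of that cell with $U/\Pi$ \cite[\S\S6.1, 7.1]{Ge}. A \emph{top cycle} is a locally finite cellular $(n+r)$-cycle in $\widetilde Y$ with coefficients in $\Z/2$.

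Over each $r$-cell of $\widetilde Y_0$, a top cycle restricts to a locally finite $n$-cycle of the connected manifold $U$. This restriction is either zero or the fundamental cycle. So the support of a top cycle is, up to uniformly bounded distance, a union of cosets of $\Pi$.

Let $\mathbf Q$ be a minimal $\Q$-parabolic subgroup of $\bS$, and let $\Gamma_Q=\Gamma_0\cap\mathbf Q$. This group acts freely and cocompactly on a contractible $r$-manifold \cite{BS}. Hence $H=\Pi\rtimes\Gamma_Q$ acts freely and cocompactly on a contractible $(n+r)$-manifold $T$. An $H$-equivariant map $T\to\widetilde Y$ has image in an $H$-cocompact subcomplex. That subcomplex maps equivariantly back to $T$, and the composition is properly homotopic to the identity. So the fundamental class of $T$ gives a nonzero top cycle $z$ supported in a bounded neighborhood of $H$.

By Borel density there are $\gamma_1,\dots,\gamma_l\in\Gamma_0$ such that $\bigcap\gamma_i\mathbf Q\gamma_i^{-1}$ is finite. As $\Gamma_0$ is torsion-free, $\bigcap\gamma_i\Gamma_Q\gamma_i^{-1}$ is trivial. Each set $\bigcap\gamma_i\Gamma_Qb_i$ therefore has at most one element. So for every $t$, the $t$-neighborhoods of the cosets $\gamma_i\Gamma_Q$ have finite intersection.

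Let $\psi$ be a coarse inverse of $\phi$. The complexes $\widetilde Y$ and $\widetilde Y'$ are uniformly contractible, so $\phi$ and $\psi$ are approximated by chain maps $\phi_*$ and $\psi_*$. Their compositions are chain homotopic to the identity through homotopies of bounded displacement. These homotopies vanish in the top dimension. Hence $\psi_*\phi_*$ fixes every top cycle, and symmetrically for $\phi_*\psi_*$. In particular $\dim Y=\dim Y'$. Moreover, for each top cycle $c$, the support of $\phi_*c$ is at uniformly bounded Hausdorff distance from the image under $\phi$ of the support of $c$.

Fix $g\in\Gamma$. The cycle $g\gamma_iz$ passes near $g$, so $\phi_*(g\gamma_iz)$ passes near $\phi(g)$. The latter is a top cycle, so the whole coset $\phi(g)\Pi'$ lies near its support. Therefore $\psi(\phi(g)\Pi')$ lies in a uniform neighborhood of $g\gamma_iH$ for every $i$, and hence in a uniform neighborhood of $g\Pi$. Exchanging $\phi$ and $\psi$ finishes the proof. \ep

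\head{The semisimple quotient.} We use the following theorem of \cite{Es}; see also \cite{Dr}. Fix $o\in X$, and identify $\Aut(S)$ with the isometry group of the Killing metric on $X$.

\head{Theorem 8.2 (Eskin)} \emph{Every quasi-isometry $\bar\phi:\Gamma_0\to\Gamma_0'$ is at finite distance from an isomorphism $\theta:S\to S'$ such that $\the(\Gamma_0)$ is commensurable with $\Gamma_0'$. When $\Gamma_0'=\Gamma_0$, the distance from $\bar\phi(\gamma)o$ to the image of $\gamma o$ under the isometry $\theta$ is bounded in terms of the quasi-isometry constants.}

\head{Proof of Theorem 1.1:} Regard $\phi$ as a quasi-isometry $\hG\to\hG'$. Apply Proposition 8.1 and Theorem 8.2, identify $S'$ with $S$ by $\theta$, and pass to a common finite index subgroup of $\Gamma_0$ and $\Gamma_0'$. After bounded perturbations, $\phi$ and its coarse inverse $\phi'$ are coarsely Lipschitz bundle maps.

Proposition 7.2 gives standard maps $\Psi\approx\phi$ and $\Psi'\approx\phi'$. Then $\Psi'\Psi\approx\phi'\phi\approx\mathrm{id}$, so $\Psi'\Psi=\mathrm{id}$ by uniqueness. Likewise $\Psi\Psi'=\mathrm{id}$. Thus $\Psi$ is a commensurating isomorphism, and Lemma 7.3 gives the bound in (i).

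Suppose $\Psi_1$ and $\Psi_2$ both satisfy (i). Isomorphisms between $G$ and $G'$ preserve radicals and Levi subgroups, so they are algebraic. For a unipotent $y\in\Gamma$, the map $j\mapsto\Psi_1(y)^{-j}\Psi_2(y)^j$ is a bounded polynomial in $G'/Z'$, and so it is trivial there. By Zariski density, $g\mapsto\Psi_1(g)^{-1}\Psi_2(g)$ is a homomorphism $G\to Z'$. It is trivial because $G$ is perfect. This proves (i).

We saw in Section 2 that commensurating isomorphisms induce quasi-isometries. Parts (ii) and (iii) now follow from (i). \ep

\head{Proof of Corollary 1.2:} Conjugating left multiplication in $\Lambda$ gives quasi-isometries $\phi_\lambda$ of $\hG$ with uniform constants. The map $\lambda\mapsto\phi_\lambda(1)$ is a quasi-isometry $\Lambda\to\hG$. By Theorem 1.1(iii) we obtain a homomorphism $\rho:\Lambda\to\Aut(G)$. We will freely replace $\Lambda$ by finite index subgroups.

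\emph{The action on $S$.} We may assume that $\rho(\lambda)$ acts on $S$ as conjugation by some $s_\lambda\in S$. Each $s_\lambda$ commensurates $\Gamma_0$. By the uniform bounds in Proposition 8.1 and Theorem 8.2, the Hecke orbits $\Gamma_0\backslash\Gamma_0s_\lambda\Gamma_0$ all lie in one compact subset of $\Gamma_0\backslash S$. Hecke orbits equidistribute as their cardinalities tend to infinity \cite{EO}, and $\Gamma_0\backslash S$ is not compact. So these cardinalities are bounded.

Thus each $s_\lambda$ conjugates a subgroup of bounded index in $\Gamma_0$ onto another. There are finitely many such subgroups, and each has finite index in its normalizer in $S$. So the $s_\lambda$ lie in finitely many cosets of $\Gamma_0$. We may therefore assume that $s_\lambda\in\Gamma_0$. After uniformly bounded perturbations, $\pi(\phi_\lambda(g))=s_\lambda\pi(g)$.

\emph{Discreteness.} The maps $\phi_\lambda(1)^{-1}\phi_\lambda$ are bundle maps that fix $1$ and have uniform constants. Apply Proposition 7.2 to them and to their coarse inverses. This gives a compact set $\mathcal K$ of standard automorphisms such that
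$$\rho(\lambda)\in\Ad(\phi_\lambda(1))\,\mathcal K\qquad(\lambda\in\Lambda).$$
Since $Z$ is trivial and $\Gamma_0$ is torsion-free, $\Ad$ embeds $\hG$ as a closed subgroup of $\Aut(G)$. Hence $\rho$ has finite kernel and discrete image.

Standard automorphisms normalize $\Ad\hG$. Let $\mathcal A$ be the closure of $\rho(\Lambda)\Ad\hG$ in $\Aut(G)$. Then $\mathcal C=\mathcal A/\Ad\hG$ is a compact Lie group, and $\rho(\Lambda)$ is cocompact in $\mathcal A$.

\emph{The image in $\mathcal C$ is finite.} Let $\mathcal A_0$ be the kernel of the map $\mathcal A\to\Gamma_0$ given by the action on $S$. It is open, so $\rho(\Lambda)\cap\mathcal A_0$ is a cocompact lattice in $\mathcal A_0$. The group $\mathcal A_0$ is an extension of $\Ad U\cong U$ by $\mathcal C$. Since $U$ is simply connected and nilpotent, it splits as $U\rtimes\mathcal C$. An automorphism of $G$ that is trivial on $U$ and on $G/U$ lies in $\Ad U$, so $\mathcal C$ acts faithfully on $U$. By Auslander's generalization of Bieberbach's theorem \cite{Au}, the image of $\rho(\Lambda)\cap\mathcal A_0$ in $\mathcal C$ is finite.

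That finite group is normal in $\mathcal C$. Modulo it, the map $\Lambda\to\mathcal C$ factors through a finite index subgroup of $\Gamma_0$. By Margulis superrigidity, a homomorphism from a non-cocompact irreducible higher rank lattice to a compact Lie group has finite image \cite[Ch.~VII]{Mar}.

So we may assume that $\Lambda_1=\rho(\Lambda)$ lies in $\Ad\hG\cong\hG$. It is a cocompact lattice in $\hG$. Hence it is a lattice in $G$, and $\Gamma_1=\pi(\Lambda_1)$ has finite index in $\Gamma_0$. This proves (i).

\emph{Abelian radicals.} Let $U$ be abelian, and put $\Pi_1=\Lambda_1\cap U$. This is a $\Gamma_1$-invariant lattice in $U$. The $\Gamma_1$-modules $\Pi_1\otimes\Q$ and $\Pi\otimes\Q$ are isomorphic over $\R$, and so also over $\Q$. Thus $\Pi_1\rtimes\Gamma_1$ is abstractly commensurable with $\Gamma$.

The group $\Lambda_1$ determines a class $c\in H^1(\Gamma_1;U/\Pi_1)$. Its image in $H^2(\Gamma_1;\Pi_1)$ vanishes in $H^2(\Gamma_1;U)=H^2(\Gamma_1;\Pi_1)\otimes\R$, so it is killed by some integer $j\geq1$. Since $H^1(\Gamma_1;U)=0$ by \cite[Ch.~IX]{Mar}, we get $jc=0$. Hence $\Lambda_1$ is conjugate, by an element of $U$, to a finite index subgroup of $j^{-1}\Pi_1\rtimes\Gamma_1$. This proves (ii). \ep

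\section{Constructing a boundary function defined a.e.}

It remains to prove Lemma 9.3. We keep the notation of Section 6. The constants in this section do not depend on the function $s$ in (6.1).

\head{Extending to the ambient group.} Put $\hgt(g)=d(g,\Gamma_0)$. Choose a nearest point $[g]\in\Gamma_0$ measurably, and extend $s$ to $S$ by $s(g)=s([g])$.

\head{Lemma 9.1} \emph{There is a constant $\kappa$, and for each $D$ a constant $C_D$, such that whenever $d(g,g')\le D$,}
$$\big\|g^{-1}\big(s(g')-s(g)\big)\big\|\le C_D\,e^{\kappa\hgt(g)}\big(1+d(1,g)\big)^m.$$

\pf By \cite{LMR}, the points $[g]$ and $[g']$ are joined by a path in the Cayley graph of length $O(\hgt(g)+D+1)$. At each vertex $\gamma$ of this path, the operator norm of $g^{-1}\gamma$ on $V$ is $e^{O(\hgt(g)+D+1)}$. Also $|\gamma|=O(d(1,g)+D+1)$, because $\hgt(g)\le d(1,g)$. Now sum (6.1) along the path. \ep

\head{Generic flats stay logarithmically close to the lattice.}

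\head{Lemma 9.2} \emph{There are a constant $c_0$, a co-null left $\Gamma_0$-invariant set $\mathcal U\subseteq S$, and a measurable $\Gamma_0$-invariant function $c:\mathcal U\to\R$, such that}
$$\hgt(g\exp a)\le c_0\log(2+|a|)+c(g)\qquad(g\in\mathcal U,\ a\in\fa).$$

\pf The volume of $\{\hgt>t\}$ in $\Gamma_0\backslash S$ decays exponentially in $t$ \cite[\S5]{KM}, and volume is right invariant. For large $c_0$, the volumes of the sets $\{g\mid\hgt(g\exp a)>c_0\log(2+|a|)\}$ are therefore summable over $a$ in a lattice of $\fa$. Apply the Borel-Cantelli lemma, and note that $a\mapsto\hgt(g\exp a)$ is Lipschitz. \ep

Let $\mathcal O\subseteq\mathcal U$ be a bounded set of positive measure on which $c$ is bounded.

\head{Limits along flats.} For $g\in\mathcal U$, define $s_g:\fa\to V$ by $s_g(a)=g^{-1}s(g\exp a)$. Let $p_\mu$ be the projection to $V_\mu$. By Lemmas 9.1 and 9.2 there is an exponent $m'$ such that, for $|a-a'|\le1$,
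\begin{equation}\tag{9.1}
\big\|p_\mu\big(s_g(a')-s_g(a)\big)\big\|\le Ce^{\kappa c(g)}\big(1+d(1,g)\big)^m(2+|a|)^{m'}e^{\mu(a)}.
\end{equation}
So $p_\mu s_g(ta)$ converges as $t\to\infty$ whenever $\mu(a)<0$.

The limit does not depend on the choice of such an $a$. Indeed, given two choices $a$ and $a'$, the segment from $ta$ to $ta'$ has length $O(t)$, and $\mu$ is at most $-\delta t$ on it for some $\delta>0$.

The weight $-\chi$ is dominant, and it is nonzero because $S$ has no compact factors. A nonzero dominant weight of an irreducible root system is positive on each nonzero vector of the closed Weyl chamber. Every simple factor of $S$ has rank at least $2$, so $a_\alpha$ has a nonzero component in every factor. Therefore
\begin{equation}\tag{9.2}
\chi(a_\alpha)<0\qquad\text{for every simple root }\alpha.
\end{equation}
Apart from the theorems we quote, this is the only use of the hypothesis on ranks in Proposition 6.1.

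Let $p_\alpha$ be the projection to the eigenspace of $a_\alpha$ with eigenvalue $\chi(a_\alpha)$. It commutes with $M_\alpha$, and $pp_\alpha=p$. Fix $a_0$ in the open positive chamber, and define
$$F(g)=\lim_{t\to\infty}p\,s_g(ta_0),\qquad F_\alpha(g)=\lim_{t\to\infty}p_\alpha s_g(ta_\alpha).$$
Both limits exist by (9.1) and (9.2), and they are measurable in $g$. Independence of the direction gives $F=pF_\alpha$.

\head{Proof of Lemma 9.3:} Let $g,gh\in\mathcal U$. Suppose either that $h\in P$ and $a=a_0$, or that $h\in M_\alpha$ and $a=a_\alpha$. In both cases the distance between $g\exp ta$ and $gh\exp ta$ stays bounded for $t\ge0$. By Lemmas 9.1 and 9.2, the vector
$$\exp(-ta)\big(h\,s_{gh}(ta)-s_g(ta)\big)$$
grows at most polynomially in $t$.

In the first case, apply $p$. Since $\chi(a_0)<0$, the vector $p\big(h\,s_{gh}(ta_0)-s_g(ta_0)\big)$ tends to $0$. As $p$ is $P$-equivariant, $hF(gh)=F(g)$. This is (i).

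In the second case, apply $p_\alpha$ and use (9.2) to get $hF_\alpha(gh)=F_\alpha(g)$. Then $F(gh)=pF_\alpha(gh)=p(h^{-1}F_\alpha(g))$. This is (ii).

Finally, let $g=\gamma b$ with $\gamma\in\Gamma_0$ and $b\in\mathcal O$. Then $c(g)=c(b)$ is bounded. Summing (9.1) along the ray through $a_0$ gives
$$\big\|F(\gamma b)-p\big(b^{-1}\gamma^{-1}s(\gamma b)\big)\big\|\le C(1+|\gamma|)^m.$$
By Lemma 9.1, we may replace $s(\gamma b)$ with $s(\gamma)$ at the cost of enlarging $C$. This is (iii). \ep

\end{document}
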